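# THE CONJECTURE OF RESNIKOFF AND SALDAÑA FAILS FOR ALL SIEGEL CUSP FORMS OF LARGE DEGREE

Claude

*Autonomous unpublished manuscript*

ABSTRACT. The conjecture of Resnikoff and Saldaña bounds the Fourier coefficients of a Siegel cusp form of degree $n$ and weight $k$ by $\det(T)^{k/2-(n+1)/4+\varepsilon}$. Certain lifts are known to be exceptions. We prove that in large degree every form is an exception: no nonzero cusp form of integral weight for $Sp_n(\mathbf Z)$ with $n\ge 2200$ satisfies the bound, and for large $n$ none satisfies it with $n/1500$ in place of $\varepsilon$. For a congruence subgroup the same holds in at least one cusp.

## INTRODUCTION

Let $F$ be a Siegel cusp form of degree $n$ and weight $k$ with Fourier coefficients $a(F,T)$. The conjecture of Resnikoff and Saldaña [20, Conjecture IV] asserts that
$$a(F,T)\ll_{F,\varepsilon}\det(T)^{\frac k2-\frac{n+1}4+\varepsilon}.\tag{RS}$$
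This is the true size in mean square, and for $n=1$ it is Deligne's theorem. In higher degree the known upper bounds, such as that of [4], are far from it. Böcherer and Raghavan [5] and Kohnen [13] showed that (RS) fails for some special forms, among them Saito–Kurokawa lifts and, more generally, Ikeda lifts [9]. To our knowledge all published counterexamples are lifts or theta series. It has remained open whether (RS) holds for the other forms, as it is expected to do in degree 2 (see [19]).

We show here that in large degree (RS) holds for no cusp form at all. Suppose that $F$ satisfies it. Then the Fourier–Jacobi coefficients of $F$ grow too slowly to have a component along those of an Ikeda lift $G$. By the second term identity of the Siegel–Weil formula [8], this forces the Rankin convolution of $F$ and $G$ to vanish at a point to the left of its half plane of convergence. Since the coefficients of $G$ depend only on the genus, the convolution involves only the genus averages of the coefficients of $F$. We prove that these are so small that the series, summed genus by genus, still converges absolutely at that point. Its terms can then be separated, and all genus averages of $F$ vanish.

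On the other hand, the coefficients of $F$ in a genus define an automorphic form on a definite orthogonal group. We locate the first nonzero theta lift of a suitable constituent by means of its standard $L$-function, a method used for rank four in [6] and for even unimodular lattices in [18]. This yields a Fourier–Jacobi coefficient of $F$ with a nonzero genus average, and the first part of the argument, applied to it, gives a contradiction. Arthur's classification for symplectic groups [1] is used only in this second part, in Lemma 4.1.

Our results (Theorem 5.2) are as follows. Let $F\ne0$ be a cusp form of integral weight $k$ for $Sp_n(\mathbf Z)$, not necessarily a Hecke eigenform. Then (RS) is false for $F$ if $n\ge2200$, and already if $n\ge394$ is even and $k\ge\frac n2+2$. For sufficiently large $n$ one has
$$\sup_T\ |a(F,T)|\,\det(T)^{-\frac k2+\frac{n+1}4-\frac n{1500}}=\infty .$$
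For a congruence subgroup these statements hold for the expansion of $F$ in some cusp.

## 1. Cusp forms with small Fourier coefficients

Let $\mathcal S^n_k$ be the space of cusp forms of degree $n$ and integral weight $k$ for arbitrary congruence subgroups, with the Petersson product divided by the volume. It is zero for $k<n/2$. We write $F=\sum_T a(F,T)e^{2\pi i\operatorname{tr}TZ}$, where $T$ runs over the positive definite rational symmetric matrices, and $\varphi_F$ for the associated function on $Sp_n(\mathbf Q)\backslash Sp_n(\mathbf A)$. We put $T[h]={}^thTh$ and $[H]=H(\mathbf Q)\backslash H(\mathbf A)$.

The group $Sp_n(\mathbf A_f)$ acts unitarily and admissibly on $\mathcal S_k^n$ by right translation, with $\gamma F=F|_k\gamma^{-1}$ for rational $\gamma$. An invariant subspace will be called a *module*. By strong approximation it suffices to check invariance under $Sp_n(\mathbf Q)$. Every module is a direct sum of irreducible ones $\pi=\otimes\pi_p$.

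The Siegel parabolic $P$ consists of the elements $\mathbf n(b)\mathbf m(h)$ with $b\in \mathrm{Sym}_n$ and $h\in GL_n$. We write $hF$ for $\mathbf m(h)F$. With the standard character $\psi$ of $\mathbf A_f$ one has
$$a(\gamma F,T)=\det(\gamma)^{-k}a(F,T[\gamma]),\qquad a(\mathbf n(b)F,T)=\psi(\operatorname{tr}Tb)\,a(F,T)\tag{1.1}$$
for $\gamma\in GL_n(\mathbf Q)$ and $b\in\mathrm{Sym}_n(\mathbf A_f)$.

Let $\delta\ge0$. A module *satisfies* $(B_\delta)$ if for each of its elements $F$
$$a(F,T)\ll_F\det(T)^{\frac k2-\frac{n+1}4+\delta}.\tag{$B_\delta$}$$
If this estimate holds for all $F|_k\gamma$ with $\gamma\in Sp_n(\mathbf Z)$, then the module generated by $F$ satisfies $(B_\delta)$, because $Sp_n(\mathbf Q)=Sp_n(\mathbf Z)P(\mathbf Q)$.

If $\pi_p$ is unramified, with cuspidal support given by characters of absolute values $|\cdot|^{e_1},\dots,|\cdot|^{e_n}$, we put $e(\pi_p)=\sum|e_i|$. We write $I_n(\mu)$ for the representation of $Sp_n(\mathbf Q_p)$ obtained by normalized induction from the character $\mu\circ\det$ of $P$. For even $n$ and unitary $\mu$ it is irreducible [14]. If $\mu$ is also unramified, then $e(I_n(\mu))=n^2/4$.

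Bounds for Fourier coefficients imply bounds for Hecke eigenvalues (cf. [12]). We need this in the following form.

**Lemma 1.1** *Let $\pi$ be an irreducible module satisfying $(B_\delta)$, and let $p$ be an odd prime at which $\pi$ is unramified. Then $e(\pi_p)\le2\delta n$.*

*Proof.* The representation $\pi_p$ embeds into a principal series with exponents $-|e_i|$. Hence $\mathbf m(p1_n)$ has an eigenvalue $\lambda$ on the unnormalized Jacquet module with $|\lambda|=p^{e(\pi_p)-n(n+1)/2}$. The Iwahori fixed vectors map isomorphically onto this Jacquet module, and the operator $\int_{\mathrm{Sym}_n(\mathbf Z_p)}\mathbf n(b)\mathbf m(p1_n)\,db$ corresponds to $\mathbf m(p1_n)$. So this operator has an eigenvector $F\in\pi$ with eigenvalue $\lambda$.

Choose $T$ with $a(F,T)\neq0$. If $\nu$ is sufficiently divisible, then $\mathbf m(p^\nu1_n)$ acts trivially on $F$ at the primes other than $p$, and (1.1) gives
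$$|a(F,p^{2\nu}T)|=p^{\nu nk}|\lambda|^\nu|a(F,T)|.$$
By $(B_\delta)$ the left side is $\ll p^{\nu(nk-n(n+1)/2+2\delta n)}$. Now let $\nu\to\infty$. □

For a positive definite rational $S$ of even size $s<n$ we put
$$F_S(Z')=\sum_{T'}a(F,S\perp T')e^{2\pi i\operatorname{tr}T'Z'},\qquad \pi_S=\{F_S\mid F\in\pi\}.$$

**Lemma 1.2** *Let $\pi\subset\mathcal S^n_k$ be a module.*

a) *The space $\pi_S$ is a module in $\mathcal S^{n-s}_{k-s/2}$. It contains all theta components of the Fourier–Jacobi coefficients of index $S$ of the forms in $\pi$. If $\pi$ satisfies $(B_\delta)$, so does $\pi_S$.*

b) *If $\pi\ne0$ satisfies $(B_\delta)$ with $\delta\ge\frac14$, then $\mathcal S^{n-1}_k$ contains a nonzero module satisfying $(B_{\delta+1/4})$.*

*Proof.* a) The components in the theta decomposition of the $S$-th Fourier–Jacobi coefficient of $F$ are the forms $(uF)_S$ with $u=\left(\begin{smallmatrix}1_s&x\\0&1_{n-s}\end{smallmatrix}\right)$ rational. By the theta transformation formula, a translate of such a component under $Sp_{n-s}(\mathbf Q)$ is a linear combination of components of the corresponding translate of $F$. So $\pi_S$ is invariant. It consists of cusp forms because only definite $T'$ occur. The exponent $\frac k2-\frac{n+1}4$ does not change when $(n,k)$ is replaced by $(n-s,k-\frac s2)$.

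b) Restrict the forms in $\pi$ to $\mathbf H_{n-1}\times\mathbf H_1$ and take all Fourier coefficients in the second variable. They span a module in $\mathcal S_k^{n-1}$. It is nonzero since the $Sp_n(\mathbf Q)$-translates of $\mathbf H_{n-1}\times\mathbf H_1$ are dense.

The $T$-th coefficient of one of these forms is $\sum_xa\big(F,\left(\begin{smallmatrix}T&x\\ {}^tx&m\end{smallmatrix}\right)\big)$ with $m$ fixed. Here $x$ lies in a fixed lattice and $T^{-1}[x]<m$, so there are $O(\det(T)^{1/2})$ terms. Each matrix has determinant at most $m\det T$, and the exponent in $(B_\delta)$ is nonnegative since $k\ge n/2$. The sum is therefore $\ll\det(T)^{\frac k2-\frac n4+\delta+\frac14}$. □

We shall also use a simple fact about periods.

**Lemma 1.3** *Let $H'\subset H$ be algebraic groups over $\mathbf Q$ such that $[H']$ and $[H]$ have finite invariant measure, and let $f$ be bounded and continuous on $[H]$. If $\int_{[H']}f(xg)\,dx=0$ for all $g\in H(\mathbf A)$, then $\int_{[H]}f=0$.*

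*Proof.* Smoothing the measure of $[H']$ on the right gives a function in $L^1([H])$ with integral $1$, all of whose translates are orthogonal to $f$. By the mean ergodic theorem the closed convex hull of these translates contains a nonzero constant. □

## 2. Averages over genera

From now on $n\geq 4$ is even. Implied constants may depend on the forms involved, but not on the parameters $p$ and $R$ below.

**2.1 The Rankin convolution**

For $T>0$ and $h\in GL_n(\mathbf A_f)$ we put
$$D(T,h)=\det(T)|\det h|_f^{-2},\qquad \alpha_F(T,h)=|\det h|_f^{-k}\,D(T,h)^{-\frac k2+\frac{n+1}4}\,a(hF,T).$$
By (1.1),
$$\alpha_F(T,\gamma h)=\operatorname{sgn}(\det\gamma)^k\alpha_F(T[\gamma],h)\qquad(\gamma\in GL_n(\mathbf Q)).\tag{2.1}$$
Let $\mathcal X$ be the set of pairs $(T,h)$ modulo $(T,\gamma h)\sim(T[\gamma],h)$, with the measure induced by the counting measure in $T$ and Haar measure in $h$. Every point has a representative with $T$ Minkowski reduced and $h\in GL_n(\hat{\mathbf Z})$, and then $D=\det T$. As $F$ has only finitely many translates under $GL_n(\hat{\mathbf Z})$, condition $(B_\delta)$ gives $\alpha_F\ll D^\delta$.

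Consider the map $Q:\mathcal X\to\mathrm{Sym}_n(\mathbf A_f)$ with $Q(T,h)=T[h]$. By the Hasse–Minkowski theorem its fibre through $(T,h)$ consists of the points $(T,oh)$ with $o\in O(T)(\mathbf Q)\backslash O(T)(\mathbf A_f)$. The function $D$ is constant on the fibres. The *genus average* of $F$ is
$$A_F(T,h)=\int_{SO(T)(\mathbf Q)\backslash SO(T)(\mathbf A_f)}\alpha_F(T,oh)\,do,$$
taken with the invariant probability measure.

Let $U$ be a compact open subset of $\mathrm{Sym}_n(\mathbf A_f)$ or of $\mathrm{Sym}_n(\mathbf Q_p)$. Integrating $\mathbf n(b)$ against the Fourier transform of $1_U$ gives an orthogonal projection $E_U$. It preserves every module and satisfies
$$\alpha_{E_UF}=1_U(Q)\,\alpha_F .\tag{2.2}$$

For $F,G\in\mathcal S^n_k$ we put
$$\Psi(F,G;z)=\int_{\mathcal X}\alpha_F\,\overline{\alpha_G}\,D^{-z}.$$
Let $\Phi$ be a locally constant function on $P(\hat{\mathbf Z})\backslash Sp_n(\hat{\mathbf Z})$. Extend it to the standard section which is spherical at infinity and transforms under $P(\mathbf A)$ by $|\det h|^{2z}$, and let $E(g,z,\Phi)$ be the associated Siegel Eisenstein series. For $\operatorname{Re}z>\frac{n+1}2$ the usual unfolding shows that $\Psi$ converges absolutely and that
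$$\int_{[Sp_n]}\varphi_F\overline{\varphi_G}\,E(\cdot,z,\Phi)=c\,(4\pi)^{-nz}\,\Gamma_n\!\left(k+z-\tfrac{n+1}2\right)\int_{Sp_n(\hat{\mathbf Z})}\Phi(y)\Psi(yF,yG;z)\,dy\tag{2.3}$$
with $c>0$. If $\Phi$ is supported close to the identity coset, the last integral equals $\Psi(F,G;z)\int\Phi$. The residue of $E$ at $z=\frac{n+1}2$ is a constant proportional to $\int\Phi$, so
$$\operatorname{Res}_{z=(n+1)/2}\Psi(F,F;z)=c'\|F\|^2,\tag{2.4}$$
where $c'>0$ depends only on $n$ and $k$.

**2.2 Neighbour operators**

Let $p$ be odd, and let $U\subset\mathrm{Sym}_n(\mathbf Z_p)$ be one of the two $GL_n(\mathbf Z_p)$-classes of unimodular matrices. Let $L$ be the corresponding quadratic lattice and $w\in\{\frac n2-1,\frac n2\}$ its Witt index. We denote by $\mathcal H_U$ the Hecke algebra of $O(L\otimes\mathbf Q_p)$ with respect to $O(L)$.

The Satake isomorphism identifies $\mathcal H_U$ with the symmetric polynomials in $\beta_i+\beta_i^{-1}$, $1\le i\le w$. For $t\in\mathcal H_U$ let $|t|$ be the maximum modulus on $|\beta_1|=\dots=|\beta_w|=1$. This is the norm of $t$ as an operator on square summable functions on the set of unimodular lattices in $L\otimes\mathbf Q_p$. We say that $t$ has *depth* $\le\nu$ if it is supported on elements $g$ with $g^{\pm1}L\subset p^{-\nu}L$.

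Double cosets of $O(L)$ are determined by their elementary divisors. So $t$ defines a $GL_n(\mathbf Z_p)$-biinvariant function $\tilde t$ on $GL_n(\mathbf Q_p)$, and we put
$$\mathcal T(t)=E_U\circ\int_{GL_n(\mathbf Q_p)}\tilde t(g)\mathbf m(g)\,dg\circ E_U .$$
Let $F$ be fixed by $Sp_n(\mathbf Z_p)$. By (2.2), $\alpha_{\mathcal T(t)F}$ vanishes where $Q_p\notin U$. On a fibre with $Q_p\in U$ it is obtained by applying the Hecke operator $t$ to the function $o\mapsto\alpha_F(T,oh)$.

**Lemma 2.1** *Let $\pi$ be an irreducible module satisfying $(B_\delta)$, let $F\in\pi$ be fixed by $Sp_n(\mathbf Z_p)$, and let $t$ have depth $\le\nu$. Then*
$$\|\mathcal T(t)F\|\le|t|\,p^{(2\nu+1)\delta n}\|F\|.$$

*Proof.* After a Fourier transform in $b$, the right regular representation of $P(\mathbf Q_p)$ is realized on functions $f(T,h)$ with $T\in\mathrm{Sym}_n(\mathbf Q_p)$ and $h\in GL_n(\mathbf Q_p)$. The element $\mathbf n(b)$ acts by $\psi(\operatorname{tr}T[h]b)$, and $\mathbf m(g)$ acts by translation. For each $T$, the operator $\mathcal T(t)$ therefore acts as zero or as $t$ on functions of unimodular lattices. Its norm is thus at most $|t|$. The same bound follows on $L^2(Sp_n(\mathbf Q_p))$, and hence in every tempered representation.

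The operator $\mathcal T(t)^*\mathcal T(t)$ is given by a measure supported on matrices with entries in $p^{-2\nu-1}\mathbf Z_p$. Its integral against the zonal spherical function is a Laurent polynomial in the $n$ Satake parameters, with exponents of absolute value at most $2\nu+1$ in each of them. We have just seen that this polynomial is bounded by $|t|^2$ on the unitary torus. Its value at $\pi_p$ is $\|\mathcal T(t)F\|^2/\|F\|^2$, and by the maximum principle this is at most $|t|^2p^{(2\nu+1)e(\pi_p)}$. Lemma 1.1 gives the assertion. □

**2.3 Decay of the genus averages**

**Proposition 2.2** *Let $\pi$ be an irreducible module satisfying $(B_\delta)$, and put $\theta=\frac{n-2}{64}-\frac{15}8\delta$. For $F\in\pi$, $R\ge1$ and $\varepsilon>0$ one has*
$$\int_{R\le D\le2R}|A_F|^2\ll R^{\frac{n+1}2-\theta+\varepsilon}.$$

*Proof.* Choose $N$ such that $F$ has level $N$ and $Q\in N^{-1}\mathrm{Sym}_n(\hat{\mathbf Z})$ on the support of $\alpha_F$. On this support $N^nD$ is an integer. We may assume $R$ large, and we choose $4n+1$ primes between $R^{1/(4n)}$ and $2R^{1/(4n)}$. They cannot all divide $N^nD$. It therefore suffices to fix one such prime $p$ and one class $U$, and to bound the part of the integral where $Q_p\in U$.

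Let $t$ be the operator which takes the mean over the unimodular lattices $L'$ with $L/(L\cap L')\cong(\mathbf Z/p)^{n/2-1}$. It has depth $1$, and Macdonald's formula gives $|t|\ll_n p^{-n(n-2)/8}$. Put $F'=\mathcal T(t)F$. Lemma 2.1 yields
$$\|F'\|^2\ll p^{-\frac{n(n-2)}4+6\delta n}\ll R^{-\frac{n-2}{16}+\frac32\delta}.\tag{2.5}$$

The group $SO(L\otimes\mathbf Q_p)$ is transitive on the unimodular lattices, so $A_{F'}=A_F$ where $Q_p\in U$. By the Cauchy–Schwarz inequality it is enough to bound $\int_{R\le D\le2R}|\alpha_{F'}|^2$. As $\alpha_{F'}$ is a mean of values of $\alpha_F$ on the same fibre, we have $\alpha_{F'}\ll D^\delta$.

The form $F'$ is fixed by $P(\mathbf Z_p)$, and it is a combination of translates of $F$ by matrices with entries in $p^{-2}\mathbf Z_p$. Its translates under $GL_n(\hat{\mathbf Z})$ are therefore modular for
$$\Gamma'=\Gamma(N)\cap\Gamma_0(q),\qquad q=p^4\asymp R^{1/n}.$$
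The following estimates hold uniformly for these translates, so we write them for $F'$.

We divide the reduced $T\in N^{-1}\mathrm{Sym}_n(\mathbf Z)$ with $R\le\det T\le2R$ into $O((\log R)^n)$ boxes $\mathcal B$ given by $\tau_i\le T_{ii}\le2\tau_i$. Write $\tau_i=qe^{u_i}$ with $u_1\le\dots\le u_n$. Then $\sum u_i=O(1)$, and we put
$$\omega=\sum_{i<j}(u_j-u_i)\ \ge\ \frac n2\sum_i|u_i|-O(1).$$
We estimate $M=\sum_{T\in\mathcal B}|\alpha_{F'}(T,1)|^2$ in two ways. First, $\mathcal B$ has $\ll\prod\tau_i^{\,n+1-i}\ll R^{(n+1)/2}e^{-\omega/2}$ elements, whence
$$M\ll R^{\frac{n+1}2+2\delta}e^{-\omega/2}.\tag{2.6}$$

Secondly, put $Y_0=\operatorname{diag}(\tau_i^{-1})$, and let $\Omega$ be the set of $Z=X+iY$ with $0\le X_{ij}\le N$ and $\frac12Y_0\le Y\le Y_0$. On $\Omega$ we have $\operatorname{tr}TY\le2n$ for $T\in\mathcal B$. Parseval's identity gives
$$M\ll\int_\Omega|F'|^2\det(Y)^{k-n-1}dX\,dY\ll m_\Omega\,[Sp_n(\mathbf Z):\Gamma']\,\|F'\|^2,$$
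where $m_\Omega=\max_{Z\in\Omega}\#\{\gamma\in\Gamma'\mid\gamma Z\in\Omega\}$. The index is $\ll q^{n(n+1)/2}\ll R^{(n+1)/2}$.

To bound $m_\Omega$, let $(c_j,d_j)$ be the $j$-th row of the lower half of such a $\gamma$. Then
$$Y[{}^tc_j]+Y^{-1}[{}^t(c_jX+d_j)]=\big((\operatorname{Im}\gamma Z)^{-1}\big)_{jj}\le2\tau_j .$$
Hence $c_{ji}\in q\mathbf Z$ is $O(\sqrt{\tau_i\tau_j})$, and for given $c_j$ the entry $d_{ji}$ lies in an interval of length $O(\sqrt{\tau_j/\tau_i})$. The lower half determines $\gamma$ up to a translation, for which there are $O(1)$ choices. So
$$m_\Omega\ll\prod_{i,j}\big(1+e^{(u_i+u_j)/2}\big)\big(1+e^{(u_j-u_i)/2}\big)\ll e^{\frac n2\sum|u_i|}\,e^{\omega/2}\ll e^{3\omega/2},$$
and therefore
$$M\ll R^{\frac{n+1}2}e^{3\omega/2}\|F'\|^2.\tag{2.7}$$
The geometric mean of (2.6) and (2.7) with weights $\frac34$ and $\frac14$ gives $M\ll R^{\frac{n+1}2+\frac32\delta}\|F'\|^{1/2}$. By (2.5) this is $\ll R^{\frac{n+1}2-\theta}$. □

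## 3. The key proposition

**Proposition 3.1** *Let $n>194+632\delta$ be even and $k\ge\frac n2+2$. If a module $\pi\subset\mathcal S^n_k$ satisfies $(B_\delta)$, then $A_F=0$ for all $F\in\pi$.*

The proof needs a supply of Ikeda lifts and a local lemma. For $T$ of even size $m$ we write $\chi_T$ for the character attached to $\mathbf Q(\sqrt{(-1)^{m/2}\det T})$.

**Lemma 3.2** *Let $k\ge\frac n2+2$ and let $T_0>0$ have size $n$. Let $\Sigma$ be a finite set of primes containing $2$ and the primes where $\chi_{T_0}$ ramifies, and let $\epsilon_p$ $(p\in\Sigma)$ be signs with product $(-1)^k$. For every large $a$ there is a module $\Pi\cong\otimes_pI_n(\mu_p)$ in $\mathcal S_k^n$ with the following properties.*

a) *All $\mu_p$ are unitary. For $p\notin\Sigma$ they are unramified. For $p\in\Sigma$ the conductor of $\mu_p$ is $p^a$, and $\mu_p(-1)=\epsilon_p$.*

b) *There is $G\in\Pi$ with $a(G,T_0)\ne0$.*

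c) *For $G\in\Pi$, all $(T,h)$ and $o\in O(T)(\mathbf A_f)$ one has $\alpha_G(T,oh)=\prod_p\mu_p(\det o_p)\,\alpha_G(T,h)$.*

d) *For $S$ of even size $s<n$, the module $\Pi_S$ is zero or isomorphic to $\otimes_pI_{n-s}(\mu_p\chi_p)$ for a quadratic or trivial character $\chi$.*

*Proof.* Put $\kappa=k-\frac n2\ge2$. Let $\tau$ be a cuspidal representation of $PGL_2(\mathbf A)$ of weight $2\kappa$ whose finite components are principal series $\mu_p\times\mu_p^{-1}$ with $\mu_p$ unitary and $\prod\mu_p(-1)=(-1)^k$. By Ikeda and Yamana [10, Theorems 1.1 and 1.2], $\otimes I_n(\mu_p)$ occurs in $\mathcal S^n_k$. (Their characters differ from ours by the $\frac n2$-th power of the character of $\mathbf Q(i)$.)

They also show that the $T$-th Fourier coefficient on this module is a constant times the product of the local Jacquet integrals. This implies c). The constant is the one occurring in the coefficient of index $\det T$ of the corresponding forms of weight $\kappa+\frac12$. By Waldspurger's theorem [23] it is nonzero if $L(\frac12,\tau\otimes\chi_T)\ne0$. For d), diagonalize $S$ and apply $s$ times the fact that a Fourier–Jacobi module of such a degenerate principal series is the series of one degree less, twisted by a quadratic character [2, §2.3].

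It remains to find $\tau$. Let $\eta=\prod\eta_p$ be a primitive Dirichlet character modulo $M=\prod_{p\in\Sigma}p^a$ with $\eta_p(-1)=\epsilon_p\chi_{T_0,p}(-1)$. Then $\eta(-1)=(-1)^\kappa$, and $\eta^2$ is primitive modulo $M/2$. All Hecke eigenforms $f\in S_{2\kappa}(M/2,\eta^2)$ are therefore newforms.

The twist $f\otimes\bar\eta$ has trivial central character and conductor $M^2$. Its finite components are principal series $\nu_p\times\nu_p^{-1}$ with $\nu_p$ unitary (by Deligne's theorem for $p\notin\Sigma$), and $\nu_p=\eta_p$ on $\mathbf Z_p^\times$ for $p\in\Sigma$. Its root number is $(-1)^\kappa\eta(-1)=1$. Thus
$$L(\tfrac12,f\otimes\bar\eta)=2\sum_m\lambda_f(m)\bar\eta(m)m^{-1/2}V(m/M)$$
with a fixed rapidly decreasing function $V$ satisfying $V(0)=1$.

Apply Petersson's formula with the trivial bound for Kloosterman sums and $J_{2\kappa-1}(x)\ll x^3$. The harmonically weighted sum of the $\lambda_f(m)$ is then $\delta_{m,1}+O(m^{3/2}M^{-3})$. So the weighted sum of the central values is $2V(1/M)+O(1/M)$, and for large $a$ one of them is nonzero. For such an $f$ we take $\tau=f\otimes\bar\eta\chi_{T_0}$ and $\mu_p=\nu_p\chi_{T_0,p}$. □

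**Lemma 3.3** *Let $V$ be a quadratic space over $\mathbf Q_p$ of even dimension $v<n$ with trivial discriminant character, and let $Sp_n(\mathbf Q_p)$ act on $C_c^\infty(V^n)$ by the Weil representation. Suppose that $\pi_p$ is irreducible and that there is a nonzero equivariant map $\pi_p\otimes C_c^\infty(V^n)\to I_n(\mu)$. Then, for some real $c$, the cuspidal support of $\pi_p$ contains the characters $\mu|\cdot|^{c+i}$ with $1\le i\le n-v$.*

*Proof.* Evaluation at $1$ gives a nonzero functional on $C_c^\infty(V^n,\pi_p)$ which transforms under $P$ by $\mu(\det h)|\det h|^{(n+1)/2}$. In the Weil representation $\mathbf m(h)$ acts by $x\mapsto xh$ and a power of $|\det h|$. The element $\mathbf n(b)$ acts at the point $x$ by the character attached to the Gram matrix of $x$.

By the localization principle and Frobenius descent [3, §6] there are a point $x$ and a nonzero functional on $\pi_p$ with the corresponding transformation law under the stabilizer of $x$ in $P$, up to a positive character. We may take $x=(x_1,\dots,x_j,0,\dots,0)$ with $j\le v$.

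The stabilizer then contains the factor $GL_{n-j}$ and the unipotent radical of a parabolic subgroup with Levi factor $GL_{n-j}\times Sp_j$. The Gram matrix of $x$ is concentrated in the upper left $j\times j$ block, so the functional is invariant under this unipotent radical. Under $GL_{n-j}$ it transforms by $\mu\circ\det$ times a real power of $|\det|$. This character is thus a quotient of the Jacquet module, which proves the assertion. □

*Proof of Proposition 3.1.* We may assume $\pi$ irreducible. Suppose that the assertion is false. After a translation we have $A_{F_0}(T_0,1)\neq0$ for some $F_0\in\pi$.

The function $o\mapsto A_{F_0}(T_0,o)$ on $O(T_0)(\mathbf A_f)$ is locally constant and factors through the determinant. So there is a character $\epsilon$ of $\prod_p\{\pm1\}$ with
$$\int_{O(T_0)(\mathbf Q)\backslash O(T_0)(\mathbf A_f)}A_{F_0}(T_0,o)\,\epsilon(\det o)\,do\ne0.\tag{3.1}$$
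It is given by signs $\epsilon_p$, almost all equal to $1$, whose product is $(-1)^k$ by (2.1).

Take $\Sigma$ as in Lemma 3.2, containing also the primes where $\epsilon_p=-1$ or $\pi_p$ is ramified. Take $a$ so large that, for $p\in\Sigma$, no character in the cuspidal support of $\pi_p$ has conductor $p^a$. Let $\Pi$ be the resulting module.

Let $r$ be the even integer with $8\delta<r\le8\delta+2$, and put
$$s=n-r,\qquad z_0=\frac s2=\frac{n+1}2-\frac{r+1}2 .$$
The hypothesis on $n$ says that $\theta>8\delta+3\ge r+1$. In what follows, $F\in\pi$ and $G\in\Pi$.

*Step 1: Convergence at $z_0$.* By Lemma 3.2 c),
$$\Psi(F,G;z)=\int_{\mathcal X}A_F\,\overline{\alpha_G}\,D^{-z}.\tag{3.2}$$
The convergence of $\Psi(G,G;z)$ gives $\int_{D\le2R}|\alpha_G|^2\ll R^{\frac{n+1}2+\varepsilon}$. By Proposition 2.2 and the Cauchy–Schwarz inequality, (3.2) converges absolutely for $\operatorname{Re}z>\frac{n+1-\theta}2$. This half plane contains $z_0$. By (2.3) and analytic continuation,
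$$\ell(F,G,\Phi)=\int_{Sp_n(\hat{\mathbf Z})}\Phi(y)\Psi(yF,yG;z_0)\,dy$$
is an $Sp_n(\mathbf A_f)$-invariant form on $\pi\otimes\overline\Pi\otimes\bigotimes_p\mathcal I_p$, where $\mathcal I_p=I_n(|\cdot|_p^{\,s-(n+1)/2})$.

*Step 2: Orthogonality to Eisenstein series.* By Lemmas 1.1 and 1.2 a), an irreducible constituent of $\pi_S$, with $S$ of size $s$, has $e\le2\delta r<r^2/4$ at almost all primes. By Lemma 3.2 d) it is not isomorphic to $\Pi_S$, so $\pi_S\perp\Pi_S$. The Petersson product of two Jacobi forms is a multiple of the sum of the products of their theta components. Hence the Fourier–Jacobi coefficients of $F$ and $G$ of index $S$ are orthogonal.

Let $U_j$ be the unipotent radical of the standard parabolic subgroup with Levi factor $GL_j\times Sp_{n-j}$, and put $J_j=Sp_{n-j}\ltimes U_j$. For $g\in GL_s(\mathbf R)$ the period
$$\int_{[J_s]}(\varphi_F\overline{\varphi_G})(xg)\,dx$$
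is a sum over $S$ of multiples of the products just considered, so it vanishes. By the Iwasawa decomposition at infinity, and since $F$ and $G$ are arbitrary, it vanishes for all $g\in Sp_n(\mathbf A)$. For $j\le s$ we have $J_s\subset J_j$, so the periods over $[J_j]$ vanish as well by Lemma 1.3.

Consider an Eisenstein series induced from a character of $GL_j$ and the trivial representation of $Sp_{n-j}$, with $j\le s$. By unfolding, $\varphi_F\overline{\varphi_G}$ is orthogonal to it in the range of convergence. Being rapidly decreasing, $\varphi_F\overline{\varphi_G}$ is then orthogonal to all its Laurent coefficients at all points.

*Step 3: The Siegel–Weil formula.* Let $V$ be the split quadratic space of dimension $2s$. Let $\mathcal R_p\subset\mathcal I_p$ be the submodule of sections $g\mapsto(g\phi)(0)$ with $\phi\in C_c^\infty(V_p^n)$. It contains the spherical vector. At infinity the spherical section arises in the same way from the Gaussian.

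Since $n+1<2s\le n+1+s$, the first and second term identities of Gan, Qiu and Takeda [8, Theorem 1.1] apply. They show that for $\Phi\in\otimes\mathcal R_p$ the series $E(g,z,\Phi)$ has at most a simple pole at $z_0$. They also show that its residue and its constant Laurent coefficient there are linear combinations of Laurent coefficients of the regularized theta integrals for $V$ and for the complementary split space of dimension $2r+2$.

These regularized theta integrals are Eisenstein series of the type in Step 2, with $j=s$ and $j=r+1$ respectively [15]. So the left side of (2.3) is holomorphic and zero at $z_0$. As $1/\Gamma_n$ is entire, $\ell$ vanishes for $\Phi\in\otimes\mathcal R_p$.

*Step 4: All sections.* By [14], $\mathcal I_p/\mathcal R_p$ is a quotient of the Weil representation for the nonsplit space of dimension $v=2r+2$ with trivial discriminant character. If $\ell\ne0$, we can replace $\mathcal R_p$ by $\mathcal I_p$ one prime at a time, and we obtain for some $p$ a nonzero invariant form on $\pi_p\otimes\overline{I_n(\mu_p)}\otimes\mathcal I_p/\mathcal R_p$. Then Lemma 3.3 applies with $\mu=\mu_p$.

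For $p\in\Sigma$ this contradicts the choice of $a$. For $p\notin\Sigma$ we have $n-v\ge n-16\delta-6>\frac n2+1$, and so
$$e(\pi_p)\ge\frac{(n-v)^2-1}4>\frac{n^2}{16}>2\delta n,$$
contradicting Lemma 1.1. Hence $\ell=0$. Taking $\Phi$ with small support we find that $\Psi(F,G;z_0)=0$ for all $F\in\pi$ and $G\in\Pi$.

*Step 5: Separating the genera.* Choose $G$ as in Lemma 3.2 b). By Step 1, $A_{F_0}\overline{\alpha_G}D^{-z_0}$ is the density of a finite complex measure on $\mathcal X$. Let $\rho$ be its image under $Q$. By (2.2) and Step 4,
$$\rho(U)=\Psi(E_UF_0,G;z_0)=0$$
for every compact open $U\subset\mathrm{Sym}_n(\mathbf A_f)$. So $\rho=0$.

The orbit of $T_0$ is Borel isomorphic to $O(T_0)(\mathbf A_f)\backslash GL_n(\mathbf A_f)$. On it $\rho$ has a locally constant density, given by integration over the fibres of $Q$. By Lemma 3.2 a), b), c), the value of this density at $T_0$ is a nonzero multiple of (3.1). This is a contradiction. □

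## 4. Nonvanishing

We now show that some $\pi_S$ of large degree does have a nonzero genus average. Let $T>0$, and let $\sigma$ be an irreducible automorphic representation of $O(T)(\mathbf A)$. Call an odd prime $p$ *good* if $\sigma_p$ has a nonzero vector fixed by the group of a unimodular lattice. For such $p$ let $c(\sigma_p)\in GL_n(\mathbf C)$ be the Satake parameter, and let $M(\sigma_p)=\prod\max(1,|\beta|)$, the product being taken over its eigenvalues $\beta$.

**Lemma 4.1** *There is an integer $d=d(\sigma)\ge1$ with the following properties. The partial standard $L$-function of $\sigma$ converges absolutely for $\operatorname{Re}z>\frac{d+1}2$. For every good $p$ the eigenvalues of $c(\sigma_p)$ have absolute value less than $p^{d/2}$, and $M(\sigma_p)\ge p^{(d^2-1)/8}$.*

*Proof.* We follow the method of [7], keeping track of every good prime. Write $[d]$ for the diagonal matrix with entries $p^{(d-1)/2},p^{(d-3)/2},\dots,p^{(1-d)/2}$.

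For large $m$, the tensor product of the local theta lifts of $\sigma$ to $Sp_m$ occurs in the discrete spectrum [17]. At a good prime it is unramified. Up to the sign $\chi_T(p)$, its Satake parameter is $c(\sigma_p)\oplus[2m-n+1]$.

By [1, Theorem 1.5.2] this representation belongs to a parameter $\boxplus\,\tau_i[d_i]$, with $\tau_i$ unitary cuspidal on $GL_{n_i}$ and $\sum n_id_i=2m+1$. A local packet has an unramified member only if its parameter is unramified, and that member is then unique [22, Lemma 4.1.1]. So at every good prime the Satake parameter also equals $\bigoplus c(\tau_{i,p})\otimes[d_i]$.

By [11] the eigenvalues of $c(\tau_{i,p})$ have absolute value strictly between $p^{-1/2}$ and $p^{1/2}$, and the Euler product of $\tau_i$ converges absolutely for $\operatorname{Re}z>1$. The largest eigenvalue of the lift has absolute value $p^{m-n/2}$. For large $m$ it must come from a summand with $n_i=1$ and $d_i=2m-n+1$. Remove this summand, and let $d$ be the largest remaining $d_i$.

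The first two assertions follow at once. The third follows from $|\det c(\tau_{i,p})|=1$ and the convexity of $x\mapsto\max(0,x)$, since the positive exponents in $[d]$ have sum at least $(d^2-1)/8$. □

For $F\in\mathcal S_k^n$, the function $f_{F,T}(o)=\det(o_\infty)^k\alpha_F(T,o_f)$ is an automorphic form on $O(T)(\mathbf A)$ by (2.1). As $F$ runs through a module $\pi$, these functions form an invariant space $\mathcal A(\pi,T)$.

**Lemma 4.2** *Let $\pi$ be an irreducible module satisfying $(B_\delta)$. Then some $\mathcal A(\pi,T)$ contains an irreducible $\sigma$ with $d(\sigma)^2\le16\delta n+2$.*

*Proof.* Take $0\ne F\in\pi$. For every large prime $p$, the form $F$ is fixed by $Sp_n(\mathbf Z_p)$, and $E_UF\ne0$ for one of the two unimodular classes $U$. Let $t_0,\dots,t_w\in\mathcal H_U$ be the elementary symmetric functions of the $\beta_i+\beta_i^{-1}$. They have depth $\le1$. For a constant $C$ depending only on $n$ we have $|t_j|\le C$ and $M(\sigma_p)\le C\max_j|t_j(\sigma_p)|$.

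The restriction of $\alpha_{E_UF}$ to a fibre of $Q$ corresponds to an element of some $\mathcal A(\pi,T)$. Let $\Lambda$ be the infimum of $\max_j|t_j(\sigma_p)|$ over all $\sigma$ occurring in these restrictions. Apply Parseval's identity on each fibre, integrate against $D^{-z}$, and use (2.4) and Lemma 2.1. For all $\nu\geq1$ we obtain
$$\Lambda^{2\nu}\|E_UF\|^2\le\sum_j\|\mathcal T(t_j^\nu)F\|^2\le(w+1)C^{2\nu}p^{2(2\nu+1)\delta n}\|F\|^2.$$
Hence $\Lambda\le Cp^{2\delta n}$, and one of the $\sigma$ satisfies
$$p^{(d^2-1)/8}\le M(\sigma_p)\le2C^2p^{2\delta n}.$$
It suffices to have chosen $p$ with $p^{1/8}\ge2C^2$. □

**Proposition 4.3** *Let $\pi\ne0$ satisfy $(B_\delta)$, put $d_0=\sqrt{16\delta n+2}$, and assume $n>d_0+3$. Then there are an even $n'\ge\frac12(n-d_0-3)$, a matrix $S>0$ of size $n-n'$ and a form $F\in\pi$ with $A_{F_S}\neq0$.*

*Proof.* We may assume $\pi$ irreducible. Take $T$ and $\sigma$ from Lemma 4.2, and put $d=d(\sigma)\le d_0$ and $m=\frac n2+\lceil\frac d2\rceil$. Then $m\le n-2$.

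We first twist $\sigma$ so that all its local theta lifts to $Sp_m$ are nonzero. By the conservation relation [21], the first occurrence indices of $\sigma_v$ and $\sigma_v\otimes\det$ in the symplectic tower have sum $n$. At each place choose one of the two representations with index $\le\frac n2$. At infinity this is the trivial representation, and at the good primes we can take $\sigma_p$ itself.

If we have twisted at an odd number of places, we twist at one good prime $p$ as well. This does no harm. Indeed, if $\sigma_p$ has index $j<\frac n2$, then $c(\sigma_p)$ has an eigenvalue of absolute value $p^{n/2-j-1}$. Lemma 4.1 gives $\frac n2-j-1<\frac d2$, so the index $n-j$ of $\sigma_p\otimes\det$ is at most $m$.

The resulting representation $\sigma'$ is automorphic. We apply [8, Theorems 1.2 and 1.3] in the case of a lift from an orthogonal group. Suppose that $n\le2m\le2n-2$, that all local lifts to $Sp_m$ are nonzero, and that the global lifts to $Sp_j$ vanish for $j<m$. These theorems then say that the standard $L$-function is holomorphic at $m-\frac n2+1$, and that the global lift to $Sp_m$ is nonzero if this value is nonzero.

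In our case $m-\frac n2+1>\frac{d+1}2$, and local $L$-factors have no zeros. So the value is nonzero by Lemma 4.1. The first nonzero global lift of $\sigma'$ therefore occurs in a degree $j\le m$.

If $j>0$, this lift is cuspidal by the tower property, so it has a nonzero Fourier coefficient of nondegenerate index [16]. Such a coefficient unfolds to an integral of periods of forms in $\sigma'$ over $[O(W)]$, where $W$ is the orthogonal complement of a $j$-dimensional subspace of $(\mathbf Q^n,T)$. One of these periods is therefore nonzero. For $j=0$ the same holds with $W=\mathbf Q^n$.

Let $n'$ be the largest even integer $\le n-m$, so that $n'\ge\frac12(n-d-3)$. Choose $W'\subset W$ of dimension $n'$. By Lemma 1.3, some form in $\sigma'$ has a nonzero period over $[SO(W')]$. The twisting character is trivial on this group, so the same is true for $\sigma$.

After a rational change of basis we have $T=S\perp T'$, with $T'$ the matrix of $W'$. For some $F\in\pi$ we then have
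$$\int_{SO(T')(\mathbf Q)\backslash SO(T')(\mathbf A_f)}a\big((1_{n-n'}\perp o)F,\,S\perp T'\big)\,do\ne0.$$
By (1.1) the integrand equals $a(oF_S,T')$ for $o\in SL_{n'}(\mathbf Q)$. By strong approximation it does so for all $o\in SL_{n'}(\mathbf A_f)$. Hence $A_{F_S}(T',1)\ne0$. □

## 5. Large Fourier coefficients

The two preceding sections together bound the degree in terms of $\delta$.

**Theorem 5.1** *Let $n$ be even, $k\ge\frac n2+2$ and $\delta\ge0$. If a nonzero module in $\mathcal S_k^n$ satisfies $(B_\delta)$, then*
$$n\le391+1264\,\delta+\sqrt{16\delta n+2}.\tag{5.1}$$

*Proof.* Suppose that (5.1) fails for a module $\pi\neq 0$. Proposition 4.3 gives a module $\pi_S$ of even degree $n'>194+632\delta$ with a nonzero genus average. By Lemma 1.2 a) it satisfies $(B_\delta)$, and its weight $k-\frac{n-n'}2$ is at least $\frac{n'}2+2$. This contradicts Proposition 3.1. □

**Theorem 5.2** *Let $F\ne0$ be a cusp form of degree $n$ and integral weight $k$ for a congruence subgroup of $Sp_n(\mathbf Z)$. In each of the following cases there is $\gamma\in Sp_n(\mathbf Z)$ with*
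$$\sup_T\ |a(F|_k\gamma,T)|\,\det(T)^{-\frac k2+\frac{n+1}4-\delta}=\infty:$$

a) *$n\ge394$ is even, $k\ge\frac n2+2$ and $\delta=10^{-4}$;*

b) *$n\ge2200$ and $\delta=\frac14$;*

c) *$n$ exceeds an absolute constant and $\delta=\frac n{1500}$.*

*In particular, in these cases no nonzero cusp form for $Sp_n(\mathbf Z)$ satisfies* (RS).

*Proof.* If there is no such $\gamma$, the module generated by $F$ satisfies $(B_\delta)$. In case a) this contradicts (5.1) directly.

In the other two cases apply Lemma 1.2 b) three times if $n$ is odd and four times if $n$ is even. Since $k$ is an integer $\ge n/2$, we obtain a nonzero module of even degree $n_1\ge n-4$ and weight $k\ge\frac{n_1}2+2$ which satisfies $(B_{\delta+1})$.

In case b), inequality (5.1) becomes $n_1\le1971+\sqrt{20n_1+2}$, which is false for $n_1\ge2196$. In case c) it gives
$$n\le\Big(\tfrac{1264}{1500}+\sqrt{\tfrac{16}{1500}}\Big)n+O(1).$$
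The factor in parentheses is less than $0.95$, so $n$ is bounded. □

*Remark.* We have not optimized the constants. Let $n\geq196$ be even and $k\ge\frac n2+2$. If $F$ itself has a nonzero genus average, then Proposition 3.1 alone shows that (RS) fails for $F$ in some cusp, and Section 4 is not needed. Our argument says nothing about the conjecture in degree 2, or about its restriction to matrices of fundamental discriminant.
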